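# Chain-level string topology for arbitrary fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an $\mathrm{IBL}_\infty$ structure on the $S^1$-equivariant chains of the free loop space, relative to constant loops, of every closed oriented manifold of dimension $n\ge3$, over any field of characteristic zero. It lifts the Chas–Sullivan bracket and cobracket. For $n\ge4$ it is canonical, is invariant under simple homotopy equivalences, and extends the known simply connected structure. This proves a conjecture of Rivera and Tolosa in characteristic zero in these dimensions. We also show that the conjecture is false over $\mathbb Z$.

## 1. Introduction

Let $M$ be a closed connected oriented smooth $n$-manifold. Chas and Sullivan [CS] showed that $H^{S^1}_*(LM,M)$ is an involutive Lie bialgebra. Sullivan [Su] outlined a chain-level refinement with operations of every genus, and Cieliebak, Fukaya and Latschev [CFL] formalized such structures as $\mathrm{IBL}_\infty$ algebras.

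Rivera and Tolosa [RTo] modelled $C_*^{S^1}(LM)$ by the cyclic chains of a categorical coalgebra. They conjectured that the relative complex carries an $\mathrm{IBL}_\infty$ structure which lifts the string Lie bialgebra and extends that of [CHV] to arbitrary fundamental groups and coefficients.

**Previous results.**

- $\mathrm{IBL}_\infty$ structures have been constructed on the dual cyclic bar complex of a Poincaré duality model, or of de Rham cohomology, and compared with string topology [CFL, CHV, NW, CV]. These complexes compute loop space homology for simply connected $M$, but not in general. In [CHV] they are proved homotopy invariant when $H^1=H^2=0$.
- For arbitrary fundamental groups, the loop product and bracket have chain-level refinements [I, BR], and pre-Calabi–Yau structures give operations on Hochschild chains [KTV]. Rivera and Takeda [RTa] model the loop product and coproduct on a triangulation, and leave the $\mathrm{IBL}_\infty$ structure as a conjecture.
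- On homology, the loop coproduct is a simple homotopy invariant [NS]. With integer coefficients, neither it nor the cobracket is a homotopy invariant [N, Sm].

**Definition.** Grading is homological. Given a complex $C$, let $V$ be $C$ with degrees raised by $n-3$. An $\mathrm{IBL}_\infty$ structure of degree $n-3$ consists of maps
$$\mathfrak p_{k,l,g}:\operatorname{Sym}^kV\to\operatorname{Sym}^lV\qquad(k,l\ge1,\ g\ge0),$$
with $\mathfrak p_{1,1,0}$ the differential, such that $\sum\hbar^{k+g-1}\hat{\mathfrak p}_{k,l,g}$ has degree $-1$ and square zero. Here $|\hbar|=2(n-3)$, and $\hat{\mathfrak p}_{k,l,g}$ is the extension to a differential operator of order $k$ on $\operatorname{Sym}V$. The sum is completed with respect to $k+l+2g$.

Multiplying $\mathfrak p_{k,l,g}$ by $a^{k+g-1}b^{l+g-1}$ preserves the relations. We use this rescaling to absorb nonzero universal constants. Signs follow the Koszul rule. Except in Theorem C, coefficients are in a field $\Bbbk$ of characteristic zero.

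**Theorem A.** *Let $n\ge3$. The construction of Sections 3 and 4 gives an $\mathrm{IBL}_\infty$ algebra $\mathcal S(M)$ whose underlying complex is quasi-isomorphic to $C_*^{S^1}(LM,M;\Bbbk)$. It has the following properties.*

1. *The operations $\mathfrak p_{2,1,0}$ and $\mathfrak p_{1,2,0}$ induce the string bracket and cobracket.*
2. *If $n\ge4$, then $\mathcal S(M)$ is independent of all choices up to $\mathrm{IBL}_\infty$ equivalence. Every orientation-preserving simple homotopy equivalence $f:M\to M'$ induces an equivalence $\mathcal S(M)\to\mathcal S(M')$ lifting $(Lf)_*$.*
3. *Let $n\ge4$, let $M$ be simply connected, and let $P$ be a Poincaré duality model of $M$. There is an $\mathrm{IBL}_\infty$ morphism from the reduced twisted dIBL algebra of $P$ used in [CFL, CHV] to $\mathcal S(M)$. It realizes $H_*^{S^1}(LM,\mathrm{pt})\to H_*^{S^1}(LM,M)$.*

Homeomorphisms are simple [Ch]. So for $n\ge4$ the whole structure, in all genera, is a topological invariant and cannot detect exotic smooth structures. It is a homotopy invariant when $\mathrm{Wh}(\pi_1M)=0$.

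$\mathrm{IBL}_\infty$ structures transfer along quasi-isomorphisms, and $\mathrm{IBL}_\infty$ quasi-isomorphisms are invertible up to homotopy [CFL]. Thus $\mathcal S(M)$ transfers to the complex of [RTo]. Over a field one could obtain *some* lift just by transferring the strict structure on homology. The content of Theorem A is that Poincaré duality determines a distinguished lift, which contains the established one in the simply connected case.

The construction is an instance of an algebraic theorem, whose terms are defined in Section 2.1.

**Theorem B.** *Let $A$ be a cell category with an $n$-Calabi–Yau form $\omega$, where $n\ge3$. Then $\omega$ has a quantization, which makes the complex $A_\natural$ of cyclic words an $\mathrm{IBL}_\infty$ algebra of degree $n-3$. For $n\ge4$, its isomorphism class depends only on $A$, with its generators, and the class of $\omega$.*

The form need not be exact, and it need only be nondegenerate up to homotopy.

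**Theorem C.** *For $M=\mathbb{RP}^5\times\mathbb{RP}^3\times S^1$, no torsion-free complex computing $H_*^{S^1}(LM,M;\mathbb Z)$ carries an $\mathrm{IBL}_\infty$ structure lifting the string bracket.*

Theorem C concerns the standard definition, with strictly graded symmetric operations. We do not address integral structures that are symmetric only up to homotopy. We also do not claim uniqueness in dimension three.

**Method and credit.** We adapt Pridham's quantization of $(-1)$-shifted symplectic structures [P] to differential operators built from matrix traces. The compatibility equation, the associative resolution of the de Rham complex, and the use of self-duality are his ideas. Related trace calculi appear in [GS, Ba], and the odd trace is used for the Turaev cobracket in [ANPS]. Local pairings come from [RTa].

## 2. Cyclic words and differential operators

### 2.1 Cell categories and forms

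A *cell category* is a dg category $A$ with finitely many objects, freely generated as a graded category by finitely many arrows $x$ of degree $\ge0$. Some generators of degree zero may be formally inverted. We compose from left to right.

A *cyclic word* is a closed path up to graded rotation. **Empty cyclic words are set to zero.** Write $A_\natural$ for the complex of cyclic words.

Adjoin a loop $c_v$ of degree $-1$, called a *ghost*, at each object. Put $c=\sum c_v$, and define a square-zero derivation by
$$Qx=dx-[c,x],\qquad Qc=-c^2 .$$
The letter $z$ will denote a generator or a ghost.

Adjoin letters $\delta z$ of degree $|z|-1$, where $\delta$ is a square-zero derivation anticommuting with $Q$. Let $\mathrm{DR}^q(A)$ be spanned by cyclic words with $q$ letters $\delta z$ and no undifferentiated ghost. On such words, the terms of $Q$ containing an undifferentiated ghost form the inner derivation $-[c,\cdot\,]$, which vanishes. So
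$$\mathrm{DR}(A)=\prod_{q\ge0}\mathrm{DR}^q(A)$$
is a complex with differential $Q+\delta$ and filtration $F^q=\prod_{j\ge q}\mathrm{DR}^j$.

Let $\mathcal R$ be the free $A$-bimodule on the $\delta z$, with differential $\delta x\mapsto[\delta c,x]-\delta(dx)$. The map $\delta c_v\mapsto1_v$ makes $\mathcal R$ the standard small resolution of $A$, shifted to degree $-2$.

For $q\ge1$, the complex $\mathrm{DR}^q$ is the cyclic tensor product of $q$ copies of $\mathcal R$, modulo $\mathbb Z/q$. In particular, $\mathrm{DR}^1$ is the shifted coHochschild complex. This gives the following fact, which does not require finitely many generators.

> **(F)** For $q\ge1$, the functor $F^q\mathrm{DR}$ takes quasi-equivalences to quasi-isomorphisms. If $A\simeq\Bbbk$, its homology has basis $(\delta c_v)^j$, $j\ge q$, in degrees $-2j$, for any one object $v$.

Introduce *momenta* $p_z$ of degree $n-3-|z|$, directed oppositely to $z$. They freely generate a shift $\mathcal R^\vee$ of the dual bimodule.

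An *$n$-Calabi–Yau form* is a cycle $\omega\in F^2\mathrm{DR}(A)$ of degree $n-4$ whose component $\omega_2$ defines a homotopy equivalence $\mathcal R^\vee\to\mathcal R$. Quasi-equivalences preserve and reflect this condition. Such forms represent left Calabi–Yau structures in the usual sense [Y], although we will not need this.

### 2.2 Generic matrices

Define a superalgebra $\Lambda_1$ with a trace as follows.

- If $n$ is odd, take $\mathrm{Mat}(1|1)$ with its supertrace.
- If $n$ is even, take $\Bbbk[\gamma]/(\gamma^2-1)$, with $\gamma$ odd and $\operatorname{tr}(a+b\gamma)=b$.

Put $\Lambda_N=\mathrm{Mat}_N\otimes\Lambda_1$. Its trace is nondegenerate, has parity $n-3$, and satisfies $\operatorname{tr}1=0$. For dual bases $e_a,e^a$,
$$\sum\pm\operatorname{tr}(Ue^a)\operatorname{tr}(e_aV)=\operatorname{tr}(UV),\qquad
\sum\pm\operatorname{tr}(Ue^aVe_a)=\kappa\operatorname{tr}U\operatorname{tr}V.\tag{1}$$
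For the second identity, the map $V\mapsto\sum\pm e^aVe_a$ kills supercommutators and has supercentral values. It is nonzero because $\Lambda_N$ is central simple. The constant $\kappa\ne0$ is computed in $\Lambda_1$ and is independent of $N$.

Replace each $z$ by a generic $\Lambda_N$-valued element of total parity $|z|$, invertible if $z$ is inverted. Let $O=O_N$ be the supercommutative algebra of its coordinates. Cyclic words give functions by taking traces.

**Lemma 1.** *Products of traces of a basis of cyclic words satisfy no linear relation valid for all $N$, apart from graded commutativity. The same holds with additional non-inverted letters.*

*Proof.* First consider a relation among single traces. Choose a longest cyclically reduced word $w$ in it, of length $\ell$. Draw $w$ as a labelled $\ell$-gon and weight its edges by independent generic elements of $\Lambda_1$. Each letter becomes an $\ell\times\ell$ matrix. The edges labelled by an inverted generator form a partial permutation, which we complete with entries $1$.

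A closed path with the same multidegree as the perimeter must use every edge. So among words of length at most $\ell$, only $w$ contributes in that multidegree. Its contribution is the trace of a product of independent generic elements, times the signed number of rotational symmetries of $w$. This is nonzero when $w\ne0$.

For a polynomial relation of degree $j$, use block diagonal matrices with $j$ blocks. Inclusion–exclusion over the blocks extracts the full polarization of the top-degree part. That part vanishes by independence of single traces. ∎

Identities of ordinary supercalculus that hold for every $N$ therefore give identities between formal expressions in cyclic words.

### 2.3 Operators

Let $\nu$ be an even parameter of degree $n-3$. Put
$$\hbar=\nu^2,\qquad \operatorname{Tr}=\nu\operatorname{tr},$$
and interpret $p_z$ as the matrix of operators $\nu\,\partial/\partial z$.

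A *monomial* is a normally ordered operator
$$\hbar^{g-1}\operatorname{Tr}(w_1)\cdots\operatorname{Tr}(w_t),\qquad g\ge0,\ t\ge1,$$
where the $w_i$ are cyclic words in the generators and all the momenta. They may contain $p_c$, but not $c$.

A monomial has *type* $(k,b)$ if it contains $k$ momenta and $b=2g+t-1$. Its *weight* is $k+3b$. Its power of $\nu$ is
$$r=k+b-1 .$$
Let $\mathfrak g$ be the span of the monomials, completed with respect to weight.

In Wick's formula for composing operators, a *contraction* lets a momentum differentiate a letter. By (1), it either joins two factors $\operatorname{Tr}$ into $\hbar\operatorname{Tr}$, or splits one factor $\operatorname{Tr}$ into two. Within a monomial, either operation lowers $k$ by one and raises $b$ by one. It therefore raises the weight by two.

Let $\dagger$ be the formal adjoint for the coordinate volume, followed by $\nu\mapsto-\nu$. Call $P$ *self-dual* if $P^\dagger=-P$.

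**Lemma 2.**

1. *The space $\mathfrak g$ is a Lie algebra. A commutator of elements of weights $\ge w$ and $\ge w'$ has weight $\ge w+w'-1$.*
2. *The operator $[Q,\cdot\,]$ preserves $\mathfrak g$ and its filtration. On $\operatorname{gr}\mathfrak g$ it is the differential, again written $Q$, induced by those of $A$ and $\mathcal R^\vee$.*
3. *We have $Q^\dagger=-Q$. The leading terms of self-dual elements are exactly the sums of monomials with $b$ even.*

*Proof.* (1) Every term of a commutator has a contraction joining its two arguments. This first contraction produces type $(k+k'-1,b+b')$. Further contractions raise the weight.

(2) Since $Q=\hbar^{-1}\sum\pm\operatorname{Tr}((Qz)p_z)$, the same count applies. It remains to check that no ghost survives. The commutator of $Q$ with a ghost translation $\partial/\partial c_v^a$ is an infinitesimal conjugation at $v$. Every $P\in\mathfrak g$ commutes with both translations and conjugations. Hence $[Q,P]$ commutes with ghost translations.

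(3) The divergence of $Q$ is its self-contraction. The contribution of $d$ consists of words of total degree $-1$ in generators of nonnegative degree, so it vanishes. Every ghost contribution contains $\operatorname{tr}1=0$. Thus $Q^\dagger=-Q$.

The map $\dagger$ fixes coordinates and momenta and negates $\operatorname{Tr}$. Up to reordering, which raises weight, it therefore acts by $(-1)^t=-(-1)^b$. ∎

### 2.4 Inserting an operator into a form

Adjoin a free noncommuting variable $\vartheta$ of degree $-1$ to $O$, and set
$$\partial a=Qa+[\vartheta,a],\qquad\partial\vartheta=\vartheta^2 .$$
Identify $a_0\vartheta a_1\cdots\vartheta a_m$ with an element of $O^{\otimes(m+1)}$, whose matrix coordinates are $z_0,\dots,z_m$. Put $y_i(z)=z_i-z_{i-1}$.

Let $\Xi^{m,q}$ be spanned by single traces of words in the non-ghost letters $x_0$, their permitted inverses, and $q$ letters $y_i(z)$. We require every index $1\le i\le m$ to occur. Put $\Xi=\prod\Xi^{m,q}$, filtered by $q$.

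**Lemma 3.** *The differential $\partial$ preserves $\Xi$. The map $\Xi\to\mathrm{DR}$ given by $[\vartheta,a]\mapsto\delta a$ is a filtered quasi-isomorphism.*

*Proof.* The differential is $Q$ plus the alternating sum of the cofaces. Up to reindexing, the cofaces are the substitutions $z_0\mapsto z_0+y_1(z)$ and $y_i\mapsto y_i+y_{i+1}$, and an inclusion. They preserve single traces. The ghost $c_0$ disappears as in Section 2.1.

On $F^q/F^{q+1}$, the cosimplicial differential is obtained from the degree-$q$ part of the cobar complex of a symmetric coalgebra. That complex has cohomology the $q$-th exterior power, concentrated in $m=q$. This statement is equivariant for the symmetric group, so it remains true after inserting the letters into cyclic words. ∎

Let $E\in\mathfrak g$ have degree $-1$ and weight $\ge2$. For $f\in\Xi$ define
$$\mu_E(f)=\nu^{-1}f|_{\vartheta=E}.$$
Each $y_i(z)$ takes the commutator of the $i$-th copy of $E$ with $z$. Thus it contracts one momentum, and the first such contraction for each $i$ is a join.

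It follows that $\mu_E(f)\in\mathfrak g$. If the inserted monomials have weights $w_1,\dots,w_m$ and there are $j$ further contractions, the result has weight
$$\sum_i(w_i-1)+2(q-m+j).\tag{2}$$
In particular, the series converges.

Let $\mu'_E(f;P)$ be the signed sum of the terms obtained by replacing one copy of $E$ by $P$. Put $D=Q+E$. We have $[D,a]=Qa+[E,a]$ and $[D,E]=E^2+D^2$. Hence, for a cycle $f$,
$$[D,\mu_E(f)]=\mu'_E(f;D^2).\tag{3}$$

The anti-involution fixing $O$ and negating $\vartheta$ commutes with $\partial$, preserves $\Xi$, and covers the identity of $\mathrm{DR}$. By averaging, every cycle $\omega\in F^2\mathrm{DR}$ has an invariant lift to a cycle $\hat\omega\in F^2\Xi$. Such lifts of homologous forms differ by the boundary of an invariant element. If $E$ is self-dual, so is $\mu_E(\hat\omega)$.

## 3. Quantization

### 3.1 Existence and uniqueness

Let $\pi$ be the weight-two part of $E$. It has type $(2,0)$. By (2), the map $P\mapsto\mu'_E(\hat\omega;P)$ does not lower weight. Its weight-preserving part $\Gamma$ comes only from $m=q=2$ and $j=0$, with $\pi$ in the other slot.

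Thus $\Gamma$ is a derivation on $\operatorname{gr}\mathfrak g$ that kills $A$. On $\mathcal R^\vee$ it is twice the composite
$$\mathcal R^\vee\xrightarrow{\omega_2}\mathcal R\xrightarrow{\pi}\mathcal R^\vee .$$
Call a cycle $\pi$ *inverse to $\omega$* if $\Gamma|_{\mathcal R^\vee}$ is homotopic to the identity.

For a Calabi–Yau form, an inverse exists and is unique up to a boundary. Indeed, a homotopy inverse of $\omega_2$ is unique up to homotopy, so it can be averaged with its transpose. Extending the homotopy as a derivation gives
$$\Gamma\simeq k\cdot\mathrm{id}\quad\text{on type }(k,b).\tag{4}$$

**Definition.** A *quantization* of $\omega$ is an operator $D=Q+E$ with the following properties. The element $E$ is self-dual, has degree $-1$ and weight $\ge2$, and its leading term is inverse to $\omega$. Moreover,
$$D^2=0,\qquad \mu_E(\hat\omega)=\nu\partial_\nu E+[D,h]\tag{5}$$
for some invariant lift $\hat\omega$ and some self-dual $h$ of degree zero and weight $\ge2$.

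**Theorem 4.** *Every Calabi–Yau form has a quantization. Two quantizations of homologous forms are the endpoints of a quantization over $\Bbbk[u,du]$, with $Q$ replaced by $Q+d_u$.*

*Proof.* For a candidate pair $(E,h)$ put
$$F_1=D^2,\qquad F_2=\mu_E(\hat\omega)-\nu\partial_\nu E-[D,h].$$
Both are self-dual. By (3),
$$[D,F_1]=0,\qquad[D,F_2]=\mu'_E(\hat\omega;F_1)-\nu\partial_\nu F_1-[F_1,h].\tag{6}$$

Start with a self-dual lift of an inverse $\pi$. In weight two, $F_1=Q\pi=0$ and $F_2=\frac12\Gamma\pi-\pi-Qh$. By (4), we can choose $h$ to make the latter vanish.

Suppose that $F_1,F_2$ have weight $\ge w\ge3$, with leading terms $f_1,f_2$. On the self-dual part of $\operatorname{gr}_w\mathfrak g$, put $\Phi=\Gamma-\nu\partial_\nu$. Equation (6) gives
$$Qf_1=0,\qquad Qf_2=\Phi f_1 .$$
Changing $(E,h)$ by elements of weight $w$, with leading terms $(a,a')$, changes $(f_1,f_2)$ by $(Qa,\Phi a-Qa')$. So the obstruction is a homology class in the cone of $\Phi$.

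By (4), on type $(k,b)$ we have
$$\Phi\simeq k-(k+b-1)=1-b .$$
Self-duality forces $b$ to be even. Hence $\Phi$ is a quasi-isomorphism and the obstruction vanishes. Induction and completeness prove existence.

For uniqueness, join the two lifts $\hat\omega$ and the two inverses $\pi$ by cycles over $\Bbbk[u,du]$. Interpolate the remaining data linearly. The errors then lie in the ideal $I$ of forms vanishing at both endpoints. Formula (4) holds over $\Bbbk[u,du]$, since it holds at an endpoint.

In weight two, the first error is zero. After changing $h$, the second is divisible by $du$, because $\Bbbk[u]du\to I$ is surjective on homology. Corrections divisible by $du$ enter the equations linearly, through $\Phi\simeq\mathrm{id}$. They remove this error. In higher weights, apply the preceding induction to $I\otimes\operatorname{gr}_w\mathfrak g$. ∎

### 3.2 Proof of Theorem B

A monomial without momenta has degree
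$$(b-1)(n-3)+\sum|w_i|.\tag{7}$$
If its weight is at least two, then $b\ge1$, so this degree is nonnegative. Thus every monomial of $E$ contains a momentum.

By Lemma 1, products of the functions $\operatorname{Tr}w$ form the symmetric algebra on $A_\natural$, shifted by $n-3$. Let a monomial of $D$ act on such a product, and collect the terms that differentiate exactly $k$ of the factors.

The first contraction with each of these factors is a join and contributes $\hbar$. Other contractions contribute nonnegative powers of $\hbar$. At least one output trace remains. So these terms have the form
$$\hbar^{k+g-1}\hat{\mathfrak p}_{k,l,g},\qquad k,l\ge1,\quad g\ge0,\quad k+l+2g-2=r .$$
The part with $r=0$ is $Q$, which acts as $d$. Thus $D^2=0$ is precisely the $\mathrm{IBL}_\infty$ relation.

Now let $n\ge4$, and write a homotopy from Theorem 4 as $d_u+D_u+du\,G_u$. The element $G_u$ has degree zero. By (7), a monomial of $G_u$ without momenta must have type $(0,1)$. This is the only type of weight $\ge2$ with $r=0$. Since $\dagger$ preserves $r$, self-duality excludes it.

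So $G_u$ is a sum of connected operations with at least one input and one output, and with $r\ge1$. The homotopy equation is $\dot D_u=[D_u,G_u]$. The ordered exponential of $-G_u$ is therefore an $\mathrm{IBL}_\infty$ isomorphism from $D_0$ to $D_1$, with linear part the identity. ∎

### 3.3 Relative structures

Let $W$ be a graded vector space with zero differential, and let $\beta:W\to\Xi$ be a chain map. Write $\beta^0,\beta^1$ for its components in $\mathrm{DR}^0=A_\natural$ and $\mathrm{DR}^1$. Put
$$C(A,W)=\operatorname{Cone}(\beta^0:W\to A_\natural).$$

**Proposition 5.** *A quantization extends to an $\mathrm{IBL}_\infty$ structure on $C(A,W)$, strictly naturally in $(W,\beta)$. For $n\ge4$, changing the quantization, or changing $\beta$ by a homotopy, changes it by an isomorphism.*

*Proof.* Choose a basis of $W$, with images $\beta_a$ and corresponding variables $w_a$ in the shifted cone. Allow $\xi_a=\hbar\,\partial/\partial w_a$ as additional factors in monomials, counted as momenta. Infinite sums over $a$ are permitted, since they act finitely on polynomials.

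Solve
$$\frac{dE_s}{ds}=\sum_a\mu_{E_s}(\beta_a)\,\xi_a,\qquad E_0=E,\tag{8}$$
recursively in the number of $\xi$'s. The only term of weight below two is $s\sum\operatorname{Tr}(\beta_a^0)\,\partial/\partial w_a$. It commutes with $O$, so it does not affect $\mu$ or its convergence.

By (3), the square of $Q+E_s$ satisfies a homogeneous linear differential equation with initial value zero. Hence it vanishes. Every new term contains a $\xi_a$, so Section 3.2 applies at $s=1$. The resulting $\mathfrak p_{1,1,0}$ is the cone differential.

The construction is natural in $(W,\beta)$. Applying it over $\Bbbk[u,du]$ and integrating as above proves the last assertion. ∎

### 3.4 Elementary moves

We use two moves on cell categories. In both, $a$ and $b$ are nonzero multiples of invertible paths, and $a,b,e$ do not involve $z$.

- A *substitution* replaces a generator $z$ by $azb+e$, where $e=0$ if $z$ is inverted.
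- An *expansion* $A\subset A'$ adds two letters $y,z$ with $Qy=azb+e$. Here $y$ is a generator, and $z$ is either a generator or the ghost of a new object.

**Lemma 6.** *Along a move, a quantization of $\omega$ induces a quantization of its image. The map on cyclic words, and on the cones of Proposition 5, is a strict $\mathrm{IBL}_\infty$ morphism.*

*Proof.* Consider an expansion. The old letters, together with $y$ and $Qy$, are coordinates on the new matrix space. In these coordinates,
$$Q'=Q+(Qy)\,\partial_y .$$
In the original coordinates, the coordinate vector field of an old variable $x$ becomes
$$\partial_x-\bigl(a^{-1}\,\partial_x(Qy)\,b^{-1}\bigr)\partial_z .\tag{9}$$
These fields define an algebra homomorphism $\iota$ on differential operators. It commutes with $[Q,\cdot\,]$ and $\nu\partial_\nu$.

The divergence of (9) is the supertrace of a sum of left and right multiplications on $\Lambda_N$. It vanishes by (1), since $\operatorname{tr}1=0$. Hence $\iota$ commutes with $\dagger$.

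Formula (9) replaces a momentum by a sum of paths, each containing one momentum. Restoring normal order only adds contractions. So $\iota$ preserves trace expressions and does not lower weight.

In the new coordinates, a ghost translation is the old translation, or zero for a new ghost, plus a vector field involving only $y$ and $Qy$. It therefore commutes with $\iota(\mathfrak g)$. Hence $\iota$ introduces no ghosts.

Finally, $\mathcal R'$ is the direct sum of the extension of $\mathcal R$ and the contractible bimodule generated by $\delta y$. So $\iota\pi$ is inverse to the image of $\omega$. Applying $\iota$ to (5) and (8) proves the lemma for expansions. For a substitution, use $azb+e$ in place of $Qy$. ∎

## 4. Manifolds

### 4.1 The model

Let $K$ be a finite simplicial complex with ordered vertices. Let $A(K)$ be the cobar construction of its categorical coalgebra [RTo], with the edges inverted. It has one generator of degree $m-1$ for each simplex of dimension $m\ge1$, and
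$$d[v_0\dots v_m]=\sum_{0<i<m}(-1)^i\bigl([v_0\dots\hat v_i\dots v_m]-[v_0\dots v_i][v_i\dots v_m]\bigr).$$

For geometric arguments we also use a model without strict inverses. Along each edge $e$, attach reversed edges $e',e''$ and two triangles exhibiting $ee'\simeq1$ and $e''e\simeq1$. The resulting simplicial set collapses to $K$, and its homotopy category is a groupoid. Let $A^+(K)$ be its cobar construction. We regard the new cells as carried by $e$.

We use the following form of Adams' theorem ([RZ]; [RTa, §2]), naturally for subcomplexes $J\subset K$.

> Adams' cubes form a topological category $\mathbf P(J)$, freely generated by cells, with cellular chains $A^+(J)$. Its functor to Moore paths in $|J|$ is a weak equivalence on morphism spaces. The space $Y(J)$ of closed words with a marked time has the coHochschild complex as its cellular chains. The map $Y(J)\to L|J|$ is a homology isomorphism.

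Send $e',e''$ to $e^{-1}$ and the added triangles to zero. This gives a quasi-equivalence $A^+(J)\to A(J)$. For a graph, this follows from asphericity. The general case follows by filtering by the number of letters from simplices of dimension at least two.

Let $\mathcal F$ be a family of subcomplexes that contains all simplices and is closed under taking subcomplexes. A superscript $\mathcal F$ denotes the span of words carried by a member of $\mathcal F$.

**Lemma 7.** *The map $A^+_\natural/A^{+,\mathcal F}_\natural\to A_\natural/A^{\mathcal F}_\natural$ is a quasi-isomorphism. If $\mathcal F$ consists of the subcomplexes of simplices, both sides compute $H_*^{S^1}(L|K|,|K|)$.*

*Proof.* The circle acts on $Y(J)$ by moving the marked time. Its fixed points are the vertices, and its other stabilizers are finite. The rational cellular chains of $Y(J)/S^1$, relative to the vertices, are $A^+(J)_\natural$. This complex therefore computes equivariant homology relative to the vertices.

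For a simplex, the inclusion of constant loops is an equivalence. Mayer–Vietoris now proves the second assertion for $A^+$.

Let $I(J)$ be spanned by words carried by a single edge. We claim that
$$A^+(J)_\natural/I(J)\longrightarrow A(J)_\natural$$
is a quasi-isomorphism. For a graph, both sides have homology the span of the nontrivial free homotopy classes. In general, use the filtration by higher letters and the quasi-equivalence on the $1$-skeleton. Apply the claim to $K$, and apply it with Mayer–Vietoris to $\mathcal F$. ∎

### 4.2 Constant loops

For a simplex $\sigma$, fact (F) shows that $F^1\Xi(A(\sigma))$ has homology only in degrees $\le-2$. Hence the natural map
$$\tau_{\ge0}\Xi(A(\sigma))\to A(\sigma)_\natural$$
is a quasi-isomorphism. Put
$$W(K)=H_*\Bigl(\operatorname*{hocolim}_{\sigma\subset K}\tau_{\ge0}\Xi(A(\sigma))\Bigr).$$
Choosing representative cycles gives $\beta:W(K)\to\Xi(A(K))$. This map is unique and natural up to homotopy. Its values are sums of terms carried by single simplices.

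A word carried by a simplex has a smallest such simplex. So $\operatorname{hocolim}A(\sigma)_\natural$ is quasi-isomorphic to the span of these words. Lemma 7 gives
$$C(A(K),W(K))\simeq C_*^{S^1}(L|K|,|K|).\tag{10}$$

### 4.3 The Calabi–Yau form

By (F), the homology of $F^2\mathrm{DR}(A(\sigma))$ is $\Bbbk$ in degree $-4$ and zero above. Acyclic carriers give a chain map of degree $-4$,
$$\mathsf a:C_*(K)\to F^2\mathrm{DR}(A(K)),\qquad\mathsf a(v)=(\delta c_v)^2 .$$
It is carried by simplices and unique up to carried homotopy. For a sufficiently fine triangulation $K$ of $M$, put
$$\omega=\mathsf a([M]).$$

Let $\sigma_z$ be the simplex carrying a letter $z$. A *local pairing* assigns to each pair $(\delta z,\delta z')$ a chain of pairs of paths. One path goes from the source of $z$ to the target of $z'$, and the other from the source of $z'$ to the target of $z$. The value must vanish if $\sigma_z\cap\sigma_{z'}=\varnothing$. Otherwise it must be carried by $\sigma_z\cup\sigma_{z'}$.

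For $A$, we take values in $A\otimes A$. For $A^+$, we allow values in $A^+\otimes A^+$, in $A\otimes A$, or in singular chains on pairs of Moore paths. In each case, local pairings form a subcomplex of the bimodule maps out of $\mathcal R\otimes\mathcal R$.

The union of two intersecting simplices is contractible. Filtering by dimension, we see that augmentation is a quasi-isomorphism from local pairings to the cochains of $K\times K$ relative to its deleted product. These compute $H^*(M\times M,M\times M\setminus\Delta)$. Thus:

> **(L)** In each case, the Thom class determines a closed local pairing, unique up to a local boundary.

**Lemma 8.** *The form $\omega$ is Calabi–Yau. It has an inverse $\pi$ that is a local pairing and represents a nonzero universal multiple of the Thom class.*

*Proof.* Let $\alpha$ represent the Thom class, and consider
$$\varphi:\mathcal R\xrightarrow{\alpha}\mathcal R^\vee\xrightarrow{\omega_2}\mathcal R\to A .$$
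Under the augmentation $A\to\Bbbk$, the form $\omega_2$ becomes a symmetrized diagonal approximation of $[M]$. So the sum of the coefficients of $\varphi(\delta c_v)$ is a nonzero universal multiple of the Thom class evaluated on $v\times[M]$. This is a nonzero constant $\lambda$, independent of $v$.

Construct a homotopy from $\varphi$ to $\lambda$ times the standard map $\mathcal R\to A$, by induction over simplices. Each obstruction is a reduced cycle of paths in a small subcomplex. It bounds in a slightly larger subcomplex, one containing a convex ball around the first. There are only $n+1$ steps, so this works for sufficiently fine $K$.

Thus $\omega_2\alpha\simeq\lambda$. Transposing gives an inverse on the other side. The symmetrization of $\alpha$ is still local and gives the same constant $\lambda$. Rescale it to obtain $\pi$. ∎

Define $\mathcal S(M)=C(A(K),W(K))$, using Proposition 5 and a quantization with this leading term $\pi$.

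### 4.4 Proof of Theorem A(2)

For fixed $K$, independence of choices follows from Theorem 4 and Proposition 5.

Let $K\subset K'$ be an elementary simplicial expansion, adding a simplex $y$ and a free facet $z$. If $\dim y\ge2$, the letter $z$ occurs exactly once in $dy$, multiplied at most by an invertible edge. If $y$ is an edge, then $Qy=-c_vy+yc_w$ has the required form for the ghost of the new vertex. So $A(K)\subset A(K')$ is an expansion in the sense of Section 3.4.

The maps $\mathsf a$ and $\beta$ are natural up to homotopy. Lemma 6 and Proposition 5 therefore give an $\mathrm{IBL}_\infty$ morphism between the two cones, where $K'$ carries the image of the fundamental class. By (10), it is a quasi-isomorphism inducing the natural map.

A simple homotopy equivalence of finite simplicial complexes is homotopic to a sequence of elementary simplicial expansions and collapses [Wh]. To change the vertex order, use a triangulation of $K\times[0,1]$ that collapses to both ends, with an order extending the two given ones. Composing and inverting the resulting quasi-isomorphisms proves the assertion. The identity of $M$ gives independence of the triangulation. ∎

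## 5. Comparison with the Chas–Sullivan operations

We first recall the geometric definitions [CS, HW].

Choose a normalized Thom cocycle $\mathrm{th}$ on $M\times M$ that vanishes on simplices missing the diagonal. Given two marked points on one or two loops, cap with the pullback of $\mathrm{th}$ and reconnect the strands by short paths. For the base points of two loops, this gives the loop product. For a base point and a second point running around the same loop, it gives the loop coproduct, modulo constant loops.

The transfer $C_*^{S^1}(LM)\to C_{*+1}(LM)$ has a natural nullhomotopy on constant loops. This defines the marking map
$$\mathsf m:H_*^{S^1}(LM,M)\to H_{*+1}(LM).$$
The string bracket and cobracket are obtained by applying $\mathsf m$, then the product or coproduct, and then forgetting base points.

Choose an invariant open neighbourhood $\mathcal N$ of the constant loops that deformation retracts equivariantly onto them. Call a word *small* if it is carried by the union of two intersecting simplices. Take $K$ fine enough that all such loops lie in $\mathcal N$.

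By Lemma 7, the isomorphism
$$H_*(\mathcal S(M))\cong H_*(LM/S^1,\mathcal N/S^1)$$
factors through the homology of $A_\natural$ modulo small words. So we may discard small output words.

**Step 1: the marking map.** For a cycle $(f,w)$ of the cone, we claim that
$$\mathsf m(f,w)=\delta f+\beta^1(w)\in\mathrm{DR}^1.\tag{11}$$
The map $\delta$ marks each letter in turn, so it is the cellular transfer. The identity $Q\beta^1=-\delta\beta^0$ gives a nullhomotopy on constant loops, natural in the simplices of $K$.

Such a nullhomotopy is unique up to homotopy. Indeed, on each simplex its source is nonnegatively graded, while its target $C_{*+1}(L\sigma)$ has homology only in degree $-1$. This proves (11).

**Step 2: the algebraic operations.** Consider the terms of the operator with $k+b-1=1$. By (8), the part of type $(2,0)$ is $\pi$ with the momenta translated by $\sum\beta_a^1\xi_a$. There is no part of type $(0,2)$, by (7).

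The part of type $(1,1)$ consists of self-contractions of $\pi$, prescribed by self-duality, and contractions involving $\pi$ and $\beta$. By locality, each of its terms contains a momentum-free trace of a small word. We may discard it.

So the bracket contracts the marks of the two cycles (11) with $\pi$.

To describe the cobracket, let $T$ be the complex of cyclic words with two ordered marks $\delta z,\delta z'$. Let $T^0$ be spanned by those in which both marks, and one of the arcs between them, are carried by one simplex. Marking one further letter gives a chain map
$$\nabla:\mathrm{DR}^1\to T/T^0 .$$
Indeed, in every term of its commutator with the differential, both marks come from the same letter. Modulo small words, the cobracket is $\nabla\mathsf m$ followed by contraction with $\pi$, up to a nonzero universal constant.

These two formulas make sense for every closed local pairing. Homologous pairings give homotopic operations. The formulas also commute with $A^+\to A$: differentiating an inverse edge twice contributes only to $T^0$. By (L), we may therefore compute on $A^+$, using any local Thom pairing with values in singular chains.

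**Step 3: a geometric pairing.** This step is closely related to the comparison theorem of [RTa]. We give the argument in the form needed here.

Let $\mathbf P^*$ be the space of paths in $\mathbf P(K)$ with a marked time. Its cells are words with a mark either inside a letter or at a junction. Its cellular chains are the shifted bimodule $\mathcal R$ of $A^+$.

By induction on the free generators, choose a multiplicative map $i$ from $A^+$ to normalized singular chains on $\mathbf P(K)$. Likewise choose a bimodule map $i$ from $\mathcal R$ to chains on $\mathbf P^*$. Require each generator to map to a fundamental chain of its cell. By the small chain theorem, we may arrange that on every singular simplex the marked point ranges over an arbitrarily small subset of $M$.

Nearby points of $M$ have overlapping barycentric supports. Join them by straight segments through the normalized coordinatewise minimum. These short paths vary continuously and stay in the union of the two carrying simplices. Define
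$$\alpha(\delta z,\delta z')=\operatorname{reconnect}\bigl(\mathrm{ev}^*\mathrm{th}\cap(i(\delta z)\times i(\delta z'))\bigr).$$
This is a closed local pairing whose augmentation is the Thom class.

Shuffle products of the chosen chains are fundamental chains for the cells of $Y(K)$, and for the twice-marked cells indexed by $T$. Letting a second point run around a loop gives $\nabla$ in cellular chains. The additional cells, with both marks inside one letter, produce a loop in $\mathcal N$ and are discarded.

The shuffle map is a coalgebra map for the Alexander–Whitney diagonal, and $\mathrm{ev}$ depends only on the marked factors. Hence the cap product passes through all unmarked factors. The geometric product and coproduct are therefore exactly the formulas of Step 2 for $\alpha$. This proves Theorem A(1). ∎

## 6. The simply connected case

Let $S$ be a commutative cochain algebra of finite type with $S^0=\Bbbk$ and $S^1=0$. Let $B_S$ be the cobar construction of its dual, and let $\theta$ be the universal twisting cochain, so that $d\theta=-\theta^2$. The ghost plays the role of the generator dual to $1\in S$.

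A *Poincaré duality model* $P$ is such an algebra that is finite-dimensional, has a closed trace $\int_P$ defining a perfect pairing, and models $M$ with its orientation. These exist by [LS]. The complex $(B_P)_\natural$ is the reduced dual cyclic bar complex of $P$. The form
$$\omega_P=\int_P(\delta c+\delta\theta)^2$$
is Calabi–Yau and has constant coefficients.

**Step 1: the dIBL structure is a quantization.** Let $E$ be the constant-coefficient second-order operator inverse to $\omega_P$. It joins or splits cyclic words by contracting two letters with the inverse pairing. So $Q+E$ gives the twisted dIBL structure of [CFL, CHV].

We have $E^2=0$. The leading term of $[Q,E]$ vanishes by invariance of the pairing, and its remaining term contains an empty trace. Thus $(Q+E)^2=0$.

Lift $\omega_P$ by graded antisymmetrization to $\hat\omega_0\in\Xi^{2,2}$. Then $\partial\hat\omega_0=Q\hat\omega_0$ is a cosimplicial cocycle with $m=2$. It lies in $F^3$ because $Q\omega_P=0$.

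By the proof of Lemma 3, the cosimplicial differential on $F^3\Xi$ is exact for $m\le2$. We can therefore cancel this cocycle by an invariant $\eta\in F^3\Xi$ with $m=1$. Exactness also gives $Q\eta=0$. So $\hat\omega_0+\eta$ is a closed lift.

Three commutators with functions kill $E$, so $\mu_E(\eta)=0$. Constant coefficients give $\mu_E(\hat\omega_0)=E=\nu\partial_\nu E$. Thus (5) holds with $h=0$.

**Step 2: comparison of forms.** Choose orientation-compatible quasi-isomorphisms
$$P\leftarrow S\to\Omega_{\mathrm{PL}}(K)$$
from the minimal Sullivan model $S$. Put $B=B_S$, and regard $\theta$ as a $B$-valued form on $K$.

On the closed star of a simplex $\tau$, evaluation at a vertex is a quasi-isomorphism
$$(\Omega_{\mathrm{PL}}(\operatorname{star}\tau)\otimes B,\ d+\theta)\to B .$$
This follows by filtering by word length. For each vertex $v$, choose a flat section $s_v$ on its star with value $1$ at $v$. Multiplication by $s_v$ is an inverse quasi-isomorphism whenever $v\in\tau$.

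Let $CK$ be the cone with apex $o$, ordered first. We construct a dg functor $g:A(K)\to B$ and extend it, locally on $K$, to a map $G$ on $A(CK)$ and its ghosts. We require
$$G(c_v)=c,\qquad G(c_o)=c+\theta,\qquad G(o\tau)=s_\tau\in\Omega_{\mathrm{PL}}(\operatorname{star}\tau)\otimes B .$$
If $v_0$ is the first vertex of $\tau$, the equations to solve are
$$dg(\tau)=g(d\tau),\qquad(d+\theta)s_\tau=\pm s_{v_0}g(\tau)+(\text{terms from proper faces}).$$
By $d^2=0$, the known terms form a cycle in the cone of multiplication by $s_{v_0}$. This cone is acyclic, so the equations can be solved inductively. Edges map to $1$.

Modulo decomposables, these are the Čech–de Rham equations relating $g$ to $\theta$. So $g$ induces the de Rham isomorphism on $\operatorname{Tor}(\Bbbk,\Bbbk)$. By the comparison theorem for connected dg algebras, $g$ is a quasi-equivalence.

For $\sigma'\subset\sigma$ and $\rho\subset C\sigma$, consider
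$$\sigma'\otimes\rho\longmapsto\int_{\sigma'}G(\mathsf a(\rho))\in F^2\mathrm{DR}(B).$$
This is a chain map by Stokes' theorem. Coning off the second factor gives a homotopy between the Alexander–Whitney diagonal and $\sigma\mapsto\sigma\otimes o$. Applying it to $[M]$ shows that
$$g(\omega)\ \text{ is homologous to }\ \int_{[M]}(\delta c+\delta\theta)^2 .$$
The latter is homologous to the image of $\omega_P$ under the quasi-isomorphism $B_P\to B$.

**Step 3: realization by moves.** Choose a maximal tree. Substitutions turn all other generators into loops at one vertex. Thus $A(K)$ is obtained from a one-object cell category $A_1$ by expansions.

By simple connectivity, every inverted generator $e$ of $A_1$ satisfies $e-1=db_e$ for some $b_e$. Expand by adding generators with
$$dy_e=e-1,\qquad dy'_e=y_e-b_e .$$
Call the results $A'\supset A(K)$ and $A'_1\supset A_1$. Adjoining an acyclic pair of non-inverted generators is a quasi-isomorphism on cyclic words. Hence $\mathcal S(M)\to C(A',W(K))$ is an equivalence.

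Let $B_0$ be the subalgebra generated by the $e^{\pm1}$ and $y_e$. It is a free product of copies of the endomorphism algebra of a vertex in $A(\Delta^2)$, so $B_0\simeq\Bbbk$.

Treat the remaining generators $x$ in order of degree. If $B'$ is generated by those already treated, then $B'\to B'*B_0$ is a quasi-isomorphism. So a substitution puts $dx$ in $B'$. We obtain $A'_1=B_1*B_0$, with $B_1$ generated in positive degrees. In particular, $B_1\subset A'$ is a sequence of expansions.

By [BL], each of $B_1$ and $B_P$ is isomorphic to a minimal model with acyclic pairs adjoined. The two minimal models are isomorphic, compatibly up to homotopy with their maps to $B$. Here $g$ is extended to $A'$ by $y'_e\mapsto0$. These isomorphisms are composites of substitutions, since they are linear modulo generators of lower degree.

By Step 2 and (F), the Calabi–Yau classes correspond. Step 1, Theorem 4 and Lemma 6 now give
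$$(B_P)_\natural\simeq(B_1)_\natural\longrightarrow C(A',W(K))\simeq\mathcal S(M)$$
as $\mathrm{IBL}_\infty$ algebras. On homology this is the passage from one constant loop to all constant loops. This proves Theorem A(3). ∎

## 7. Integer coefficients: proof of Theorem C

Put $X=\mathbb{RP}^5\times\mathbb{RP}^3$, so that $M=X\times S^1$ is oriented of dimension $9$. Let $u,v$ be the degree-one generators of $H^*(X;\mathbb F_2)$, with $u^6=v^4=0$.

Let $a\in H^3(X;\mathbb Z)$ be the integral Bockstein of $uv$. Its reduction is $u^2v+uv^2$, so $a^2$ reduces to $u^4v^2\ne0$. The Poincaré dual $\bar a\in H_5(X;\mathbb Z)$ therefore has a self-intersection $\bar a\cdot\bar a$ that is nonzero modulo $2$.

Let $Z_j\subset LM$ consist of the loops $t\mapsto(q,s+jt)$. It is $S^1$-invariant, and evaluation identifies it with $M$. The loop product of two classes on $Z_1$ is their intersection product, placed on $Z_2$.

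Let $x\in H_5^{S^1}(LM,M;\mathbb Z)$ be represented by $\bar a\times\{0\}\subset Z_1$. Its marking is $\pm\bar a\times[S^1]$. So $[x,x]$ is represented by $\pm(\bar a\cdot\bar a)\times[S^1]$ on $Z_2$.

The Borel construction of $Z_2$ is $X\times B\mathbb Z/2$, and the circle maps to the generator of $H_1(B\mathbb Z/2)$. Hence this class is nonzero modulo $2$ there.

Now map $M$ to $(\mathbb{RP}^\infty)^2\times S^1$. The analogous space of linear loops includes, equivariantly and by a weak equivalence, into its component of the free loop space. The map $X\to(\mathbb{RP}^\infty)^2$ is injective on mod $2$ homology. So the class stays nonzero in the equivariant homology of $LM$. Its component contains no constant loops, and therefore
$$[x,x]\ne0\quad\text{in }H_3^{S^1}(LM,M;\mathbb Z).$$

In an $\mathrm{IBL}_\infty$ algebra of degree $6$, a representative $\tilde x$ of $x$ has odd shifted degree $11$. Graded symmetry gives $2\mathfrak p_{2,1,0}(\tilde x,\tilde x)=0$. On a torsion-free complex this forces $\mathfrak p_{2,1,0}(\tilde x,\tilde x)=0$, contradicting $[x,x]\ne0$. ∎

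The integral cyclic chain complexes of [RTo], and their cones on constant loops, are torsion-free. So the conjecture fails over $\mathbb Z$.
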